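\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\calF}{\mathcal F}
\newcommand{\oD}{\overline D}
\newcommand{\del}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Anisotropic minimal disks]{Uniqueness and embeddedness of anisotropic minimal disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Jordan curve in $\RR^3$ of total curvature less than $4\pi$ bounds only one minimal disk (Nitsche), and this disk is
embedded (Ekholm, White and Wienholtz). We ask what remains of these theorems when area is replaced by an even
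elliptic integrand. Nitsche's theorem turns out to fail for every integrand which is not a multiple of the area.
Our main result is that uniqueness and embeddedness nevertheless hold for all integrands, however anisotropic,
provided no height function has more than two local maxima on the curve. They also hold under an explicit bound on
the total curvature which reduces to $4\pi$ in the isotropic case. No monotonicity formula is used.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the following question. Let $F$ be a norm on $\RR^3$, smooth away from the origin, whose Hessian
\[
A(e)=D^2F(e)|_{e^\perp},\qquad e\in\bS^2,
\]
is positive definite. We call $F$ an \emph{integrand}. It assigns to a surface $\Sigma$ with unit normal $N$ the energy
\[
\calF(\Sigma)=\int_\Sigma F(N)\,dA,
\]
and the critical points of $\calF$ are called $F$-minimal. Which Jordan curves $\Gamma$ bound at most one
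$F$-minimal disk, and when must such a disk be embedded?

For the area, $F(e)=|e|$, there are two classical answers to the first question. Rad\'o \cite{Ra} proved uniqueness
when $\Gamma$ projects injectively onto a convex plane curve, and Nitsche \cite{Ni73} proved it when the total curvature
$\kappa(\Gamma)$ is less than $4\pi$. Ekholm, White and Wienholtz \cite{EWW} showed that Nitsche's disk is embedded.
Rad\'o's theorem has anisotropic versions \cite{CvdM,MW}. The proofs of the other two depend on features special to the
area, and to our knowledge it has remained open whether they extend to general integrands. We say more about this
background in \S 2.

Throughout, $D$ is the open unit disk, and an \emph{$F$-minimal disk spanning $\Gamma$} is a continuous map
$X:\oD\to\RR^3$ which is a smooth $F$-minimal immersion on $D$ and maps $\del D$ homeomorphically onto $\Gamma$. It is
not assumed to be stable or to have finite area, and $\Gamma$ need not be smooth. Two disks are identified if they differ
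by a reparametrization.

The first theorem says that Nitsche's theorem, as stated, characterizes the area.

\begin{theorem}\label{t:fail}
If $F$ is not constant on $\bS^2$, then there is a smooth Jordan curve $\Gamma$ with $\kappa(\Gamma)<4\pi$ which bounds two
distinct smooth embedded $F$-minimal disks.
\end{theorem}

In fact no bound $\kappa(\Gamma)<2\pi+\epsilon$ gives uniqueness for all integrands at once, see \S 6. A hypothesis
which does should be affinely invariant, since the class of integrands is. Let $\mu(e)$ be the number of local
maxima on $\Gamma$ of the height function in the direction $e$; a precise definition is given in \S 2. By Milnor's
formula \cite{Mi}, the condition $\kappa(\Gamma)\le4\pi$ says that $\mu\leq 2$ on average. Our main result is that the
pointwise form of this inequality suffices for every integrand.

\begin{theorem}\label{t:main}
Let $\Gamma$ be a Jordan curve with $\mu(e)\le2$ for all $e\in\bS^2$. Then for every integrand $F$, there is at most one
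$F$-minimal disk spanning $\Gamma$, and any such disk is embedded.
\end{theorem}

In Kuiper's terminology \cite{Ku}, these are the curves of superbridge number at most two. They include all simple
pentagons, and all Jordan curves whose coordinates are trigonometric polynomials of degree two. The number $2$ cannot be
replaced by $3$, even for the area: the contours on Enneper's surface, some of which bound several minimal disks
\cite{Ni68}, are trigonometric polynomials of degree three.

The same method gives a criterion in terms of total curvature. Let $\theta(F)\in(0,1]$ be the ratio of the
smallest to the largest of all the eigenvalues of $A(e)$, $e\in\bS^2$.

\begin{theorem}\label{t:tc}
If $\kappa(\Gamma)<2\pi(1+\theta(F))$, then there is at most one $F$-minimal disk spanning $\Gamma$, and any such disk is
embedded.
\end{theorem}

For the area $\theta=1$, and we recover the constant $4\pi$. We do not claim that this bound is optimal for other
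integrands, and we do not address existence. If $\Gamma$ is smooth and lies on a strictly convex surface, then White
\cite{W91} proved that there is an embedded $F$-minimal disk, so for such curves `at most one' becomes `exactly one'.

The idea of the proof is to work on the sphere of directions. Given two points of a disk, let $m(e)$ be the lowest
level below which they can be joined, height being measured in the direction $e$. When this level is attained at an
interior saddle, $m$ is a branch of the support function, and so solves a linear elliptic equation $Lm=0$; for the area,
$L=\Delta+2$. We show that $m$ remains a subsolution when the saddle jumps or runs into the boundary. A
self-intersection, or a second disk, then produces a nonnegative subsolution $g$ which vanishes wherever $\mu=1$, and
at one at least of $\pm e$ wherever $\mu(e)=2$. Minkowski's inequality for mixed volumes, or the Faber--Krahn
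inequality, shows that a subsolution cannot have so small a support.

Here is the plan. In \S 2 we review earlier work and record the local structure of $F$-minimal surfaces. The operator $L$
is studied in \S 3, and the levels $m(e)$ in \S 4. Theorems \ref{t:main} and \ref{t:tc} are proved in \S 5, and
Theorem~\ref{t:fail} in \S 6.

\section{Anisotropic minimal disks}
\subsection{Earlier results}
Nitsche's argument shows that every minimal disk spanning a curve with $\kappa(\Gamma)<4\pi$ is strictly stable, and
then appeals to the Morse theory of the Dirichlet integral. The stability follows from the Gauss--Bonnet formula and the
criterion of Barbosa and do Carmo \cite{BdC76} that a Gauss image of area less than $2\pi$ is stable. The theorem was
refined and carried over to hyperbolic space by Li-Jost \cite{LJ}, and recently to Riemannian balls of pinched negative
curvature by Alvarez, Lefeuvre, Lowe and Smith \cite{ALLS}. The embeddedness theorem \cite{EWW} covers surfaces of all
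topological types, and rests on an extension of the monotonicity formula.

For a general integrand, conformal parametrizations are no longer harmonic, and by a theorem of Allard \cite{Al} the usual
monotonicity formula is available only for integrands linearly equivalent to the area. The results closest to ours are
these. Clarenz \cite{Cl} generalized the stability criterion of Barbosa and do Carmo. Clarenz and von der Mosel
\cite{CvdM} showed that a stable surface whose boundary is a graph over a strictly convex plane curve is itself a graph,
and M\"uller and Winklmann \cite{MW} proved a corresponding uniqueness theorem for partially free boundaries. White
\cite{W87,W91} developed a compactness and existence theory for embedded surfaces whose boundaries lie on a convex
surface.

Theorem~\ref{t:main} applies to curves which satisfy none of these convexity hypotheses. An example is
\[
t\longmapsto(\cos2t+\sin t,\ \sin2t,\ \cos t).
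\]
This Jordan curve passes through the origin, which is inside the triangle spanned by its points $(-2,0,0)$ and
$(1,0,\pm1)$. The plane of this triangle does not support the curve. So the origin is interior to the convex hull, and
the curve has no injective convex projection, parallel or central.

Several of our tools are old. The study of a disk through its plane sections goes back to Rad\'o. The linearity of the
equation for the support function is classical, and was exploited for example in \cite{RT}. The use of symmetrization
on the sphere of normals is due to Barbosa and do Carmo.

\subsection{Height functions}
Given a disk $X$ and $e\in\bS^2$, write $h_e=\la X,e\ra$. We define $\mu(e)$ to be the supremum of those $k$ for which
there are points $x_1,y_1,\dots,x_k,y_k$, in cyclic order on $\Gamma$, such that each $y_i$ is strictly higher in the
direction $e$ than both its neighbors. Thus $\mu(-e)=\mu(e)$. The total curvature $\kappa(\Gamma)$ is the supremum of the
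total curvatures of inscribed polygons. Milnor's formula for polygons \cite{Mi} and Fatou's lemma give
\begin{equation}\label{e:milnor}
\int_{\bS^2}\mu\le2\kappa(\Gamma).
\end{equation}

The Euler--Lagrange equation of $\calF$ is
\begin{equation}\label{e:EL}
\tr\big(A(N)\,dN\big)=0,
\end{equation}
where $dN$ is regarded as a symmetric endomorphism of $N^\perp$. Hence $\det dN<0$ except at the \emph{flat points},
where $dN=0$. Locally the surface is the graph of a function $u$ satisfying an elliptic equation $a^{ij}(Du)u_{ij}=0$.
Each $h_e$ solves the linear equation with the same coefficients, and the partial derivatives of $u$ solve the
linearized equation. In particular, $X(\oD)$ lies in the convex hull of $\Gamma$.

If $\Gamma$ is planar, then $X$ is a local homeomorphism of $D$ into the plane. By the degree formula and the openness of
$X$, it is a homeomorphism of $\oD$ onto the closed Jordan domain, so Theorems \ref{t:main} and \ref{t:tc} hold.
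\emph{From now on we assume that $\Gamma$ is not planar.} The theorem of Hartman and Wintner \cite{HW}, applied to the
linear equations above, then gives the following.

\begin{lemma}\label{l:local}
For each $p\in D$ and $e\in\bS^2$ there are an integer $k\ge1$ and a smooth local coordinate $z$ centered at $p$ such that
\[
h_e-h_e(p)=\operatorname{Re}z^k+O(|z|^{k+1}).
\]
Here $k\ge2$ if and only if $e=\pm N(p)$, and in that case $k=2$ unless $p$ is flat. Flat points are isolated.
\end{lemma}

Since $h_e$ has no local extremum in $D$, \emph{every component of $\{h_e>t\}$ or $\{h_e<t\}$ in $\oD$ meets $\del D$}.
These components are relatively open, hence path connected.

\section{The linear operator on the sphere}
\subsection{Saddle values}
Extend functions on $\bS^2$ to be positively homogeneous of degree one, so that $Du=\nabla u+ue$ and
$D^2u|_{e^\perp}=\nabla^2u+uI$. Let $B=(\tr A)I-A$ be the cofactor matrix of $A$. It has the same eigenvalues as $A$,
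and it is divergence free because $A=\nabla^2F+FI$ is a Codazzi tensor. Set
\[
Lu=\tr(B\,D^2u)=\operatorname{div}(B\nabla u)+(\tr B)u,\qquad
Q(u)=\int_{\bS^2}\la B\nabla u,\nabla u\ra-(\tr B)u^2 .
\]
The operator $L$ annihilates linear functions, and commutes with the antipodal map since $F$ is even.

Let $s\in D$ be a point which is not flat, and let $e_0=\pm N(s)$. For $e$ near $e_0$, the function $h_e$ has a unique
critical point $s(e)$ near $s$, and it is a nondegenerate saddle. We call $v(e)=h_e(s(e))$ the \emph{saddle value}. Then
\[
Dv(e)=X(s(e)),\qquad D^2v|_{e^\perp}=\pm(dN)^{-1}.
\]
For an invertible symmetric $2\times2$ matrix $S$ we have $\tr(BS^{-1})=\tr(AS)/\det S$, so \eqref{e:EL} gives $Lv=0$.

\begin{lemma}\label{l:mink}
If $u\in H^1(\bS^2)$ is odd then $Q(u)\ge0$, with equality only if $u$ is linear.
\end{lemma}
\begin{proof}
Minkowski's quadratic inequality, in the form proved by Hilbert \cite[\S 52]{BF}, states that a smooth function $u$ with
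$\int u\,LF=0$ satisfies $\int u\,Lu\le0$, with equality only if $u$ is linear. Since $LF$ is even, this applies to smooth
odd functions, and the inequality extends to $H^1$ by density. An odd $u\in H^1$ with $Q(u)=0$ minimizes $Q$ among odd
functions, so it solves $Lu=0$. It is therefore smooth, and so linear.
\end{proof}

\subsection{A test for subsolutions}
Inequalities $Lf\ge0$ are meant in the sense of distributions. We write $t^\pm=\max\{\pm t,0\}$.

\begin{lemma}\label{l:test}
Let $f$ be Lipschitz on an open set $U\subset\bS^2$. Suppose that for all but finitely many $e_0\in U$ there are a smooth
solution of $Lv=0$ near $e_0$, a vector $\tau\perp e_0$ and a constant $C$ such that
\[
f(e_0)=v(e_0),\qquad f(e)\ge v(e)-C\big(\la\tau,e\ra^-\big)^2\quad\text{near }e_0 .
\]
Then $Lf\ge0$ on $U$.
\end{lemma}
\begin{proof}
Let $\phi$ be a smooth function touching $f$ from above at such a point $e_0$. Then $\phi-v$ vanishes at $e_0$ together
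with its gradient. Its Hessian is nonnegative in the directions $\xi$ with $\la\tau,\xi\ra\ge0$, hence in all directions.
So $L\phi(e_0)\ge0$. Thus, away from a finite set, $f$ is a subsolution in the viscosity sense, and therefore in the sense
of distributions \cite{Is}. The finite set is removable, because $\nabla f$ is bounded and there are cutoff functions
around a point whose gradients are arbitrarily small in $L^1$.
\end{proof}

\subsection{Gap functions}
\begin{definition}
A \emph{gap function} for $(\Gamma,F)$ is a Lipschitz function $g\ge0$ on $\bS^2$ such that, with $\Omega=\{g>0\}$:
\begin{itemize}
\item[i)] $Lg\ge0$ on $\Omega$;
\item[ii)] $\mu\ge2$ on $\Omega$, and $\mu\ge3$ on $\Omega\cap(-\Omega)$.
\end{itemize}
\end{definition}

\begin{proposition}\label{p:gap}
Let $g$ be a gap function which is not identically zero. Then $\kappa(\Gamma)\ge2\pi(1+\theta(F))$. If $\mu\le2$
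everywhere, then $g(e)=\la a,e\ra^+$ for some $a\ne0$.
\end{proposition}
\begin{proof}
Testing i) against $(g-\epsilon)^+$ and letting $\epsilon\to0$ gives $Q(g)\le0$.

If $\mu\le2$, then $\Omega$ and $-\Omega$ are disjoint. The odd function $u(e)=g(e)-g(-e)$ has $Q(u)=2Q(g)\le0$, so it is
linear by Lemma~\ref{l:mink}, and $g=u^+$.

In general, ii) says that $\mathbf 1_\Omega+\mathbf 1_{-\Omega}\le\mu-1$, so $|\Omega|\le\kappa(\Gamma)-2\pi$ by
\eqref{e:milnor}. It remains to show that $q:=|\Omega|/2\pi$ is at least $\theta$, and we may assume that $q\le1$. From
$Q(g)\le0$ we have $\int|\nabla g|^2\le2\theta^{-1}\int g^2$. Symmetrization \cite{Sp} preserves this inequality, and
replaces $g$ by a radial function supported in a cap. Write it as $w(\sigma)$, $0\le\sigma\le2\pi$, where $q\sigma$ is the
area enclosed by a parallel. Then, as in \cite{BdC80},
\[
\frac{2q}{\theta}\int_0^{2\pi}w^2\,d\sigma\ \ge\ \int_0^{2\pi}\sigma(4\pi-q\sigma)\,w'^2\,d\sigma\ \ge\
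\int_0^{2\pi}\sigma(4\pi-\sigma)\,w'^2\,d\sigma\ \ge\ 2\int_0^{2\pi}w^2\,d\sigma ,
\]
because the first Dirichlet eigenvalue of the hemisphere is $2$. Hence $q\ge\theta$.
\end{proof}

\section{Mountain pass levels}
Fix an $F$-minimal disk $X$. For $x,x'\in\oD$, define
\[
m(e;x,x')=\inf_\gamma\ \max_\gamma h_e ,
\]
where $\gamma$ ranges over the paths in $\oD$ from $x$ to $x'$. This is Lipschitz in $e$, with constant $\sup|X|$. We say
that the level $m(e;x,x')$ is \emph{strict} if it exceeds both $h_e(x)$ and $h_e(x')$.

\subsection{Crosscuts}
By a \emph{crosscut} we mean any path $\beta$ in $\oD$, simple or not, with both endpoints on $\del D$. It
\emph{separates} two points $x,x'$ not on $\beta$ if a path from $x$ to $x'$ has odd intersection number with $\beta$. In
that case every path from $x$ to $x'$ meets $\beta$, so $m(e;x,x')\ge\min_\beta h_e$. The relation is unchanged when $x$
and $x'$ move in the complement of $\beta$. For $x,x'\in\del D$, it means that the endpoints of $\beta$ \emph{interlace}
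$x,x'$, i.e., lie in different components of $\del D\setminus\{x,x'\}$.

For distinct $x,x'\in D$ there is a convenient reformulation. The function $\sqrt{(z-x)/(z-x')}$ has a single valued branch
on $E=\{|z|\ge1\}\cup\{\infty\}$ equal to $1$ at infinity, which we call the principal branch. A crosscut separates $x$
from $x'$ exactly when continuation along it takes the principal branch to its negative.

\begin{lemma}\label{l:saddle}
Let $s\in D$ be a point which is not flat, let $e_0=\pm N(s)$, and let $v$ be the saddle value. There are $x,x'\in\del D$
such that, for all $e$ near $e_0$, the level $m(e;x,x')$ is strict and equal to $v(e)$.
\end{lemma}
\begin{proof}
By the Morse lemma with parameters, $h_e=v(e)+\xi^2-\eta^2$ in local coordinates depending smoothly on $e$. For $e=e_0$,
prolong both ends of a short segment of the $\xi$-axis to $\del D$ within $\{h_{e_0}>v(e_0)\}$. Likewise prolong a segment
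of the $\eta$-axis within $\{h_{e_0}<v(e_0)\}$ to points $x,x'\in\del D$. For $e$ near $e_0$, keep the four prolongations
and join them by short arcs to the displaced segments. The first crosscut then has minimum $v(e)$, and the second has
maximum $v(e)$. They meet only at $s(e)$, where they cross, so the first separates $x$ from $x'$.
\end{proof}

\subsection{Barriers}
The next proposition is the heart of the argument. It says that a strict level is always forced by a single point of the
disk. This is where simple connectivity is used.

\begin{proposition}\label{p:barrier}
Suppose that $X$ extends as an $F$-minimal immersion to a neighborhood of $\oD$, and that neither of $\pm e_0$ is the normal
at a flat point of $\oD$. Suppose that $c=m(e_0;x,x')$ is strict. Then there are a point $s\in\oD$, a smooth solution of
$Lv=0$ near $e_0$ with
\[
v(e_0)=c,\qquad Dv(e_0)=X(s),
\]
a vector $\tau\perp e_0$, and for $e$ near $e_0$ crosscuts $\beta_e$ with fixed endpoints separating $x$ from $x'$, such that
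\begin{equation}\label{e:barrier}
\min_{\beta_e}h_e\ge v(e)-C\big(\la\tau,e\ra^-\big)^2 .
\end{equation}
Moreover, $\tau=0$ unless $s\in\del D$ and $N(s)=\pm e_0$.
\end{proposition}
\begin{proof}
Write $h=h_{e_0}$. After moving $x$ and $x'$ slightly within $\{h<c\}$, we may assume that they lie in $D$.

\medskip\noindent\textbf{Step 1: A branch above the level $c$.}
No crosscut contained in $\{h>c\}$ separates $x$ from $x'$, since otherwise $m(e_0;x,x')>c$. Every point of
$\oD\cap\{h>c\}$ can be joined to $\del D$ within this set. Hence the principal branch continues to a single valued
continuous branch $w$ on
\[
P=E\cup\big(\oD\cap\{h>c\}\big).
\]
Call a point $s\in\oD$ with $h(s)=c$ \emph{bad} if there is no neighborhood $V$ of $s$ and continuous branch on $V$ which
agrees with $w$ on $P\cap V$.

\medskip\noindent\textbf{Step 2: There is a bad point.}
This is Eilenberg's separation criterion \cite{Ei}. By Lemma~\ref{l:local}, the closure of $P$ is
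$K=E\cup(\oD\cap\{h\ge c\})$. If there is no bad point, then $w$ extends continuously to $K$, and hence to a neighborhood
of $K$. Let $W$ be the component of the complement of $K$ containing $x$. It does not contain $x'$, since otherwise
$m(e_0;x,x')<c$. Choose a smooth subdomain of $W$ which contains $x$ and whose boundary lies in the neighborhood just
found. The function $(z-x)/(z-x')$ has total winding number $1$ along this boundary. This is impossible, since it equals
$w^2$ there.

\medskip\noindent\textbf{Step 3: A bad point in the interior.}
Let $s$ be bad. In a suitable neighborhood of $s$ in the plane, the set $\{h>c\}$ consists of one sector if $dh(s)\ne0$,
and of two if $s$ is a saddle. Each sector is a connected subset of $P$, so $w$ agrees on it with one of the two
local branches.

If $s\in D$, it follows that $s$ is a saddle and that its two sectors carry opposite branches. Then the ascending
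crosscuts constructed in Lemma~\ref{l:saddle} separate $x$ from $x'$. They satisfy \eqref{e:barrier}, with $v$ the saddle
value and $\tau=0$.

\medskip\noindent\textbf{Step 4: A bad point on the boundary.}
If $s\in\del D$, then some sector carries the local branch opposite to the principal one. This sector cannot meet $E$, so
it lies in $D$. It contains a regular arc $\beta(r)$, $0<r\le r_0$, issuing from $s$, along which $h-c\ge2br^k$. Here
$b>0$, and $k=1$ or $2$ according as $dh(s)\ne0$ or $dh(s)=0$. Prolong this arc to $\del D$ within $\{h>c\}$. The
resulting crosscut $\beta$ separates $x$ from $x'$.

Take $\beta_e=\beta$ and $v(e)=\la X(s),e\ra$. For $e$ near $e_0$ we have $h_e>v(e)$ on the prolongation. If $k=1$, then
$h_e\ge v(e)$ on the initial arc as well, and we take $\tau=0$. If $k=2$, write $X(\beta(r))=X(s)+r\tau+O(r^2)$, where
$\tau\perp e_0$. Then for $e$ near $e_0$,
\[
h_e(\beta(r))-v(e)\ \ge\ br^2+r\la\tau,e\ra\ \ge\ -\frac1{4b}\big(\la\tau,e\ra^-\big)^2 .\qedhere
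\]
\end{proof}

\subsection{Dependence on the direction}
We now return to a disk which is only continuous up to the boundary.

\begin{proposition}\label{p:sub}
Fix $x,x'\in\oD$, and let $U$ be the open set of directions in which $m=m(\,\cdot\,;x,x')$ is strict.
\begin{itemize}
\item[a)] If $e\in U$ and $t<m(e)$, then some crosscut in $\{h_e>t\}$ separates $x$ from $x'$.
\item[b)] $Lm\ge0$ on $U$.
\item[c)] $Dm(e)\in X(\oD)$ for almost every $e\in U$.
\end{itemize}
\end{proposition}
\begin{proof}
For $r<1$ let $X_r(z)=X(rz)$, and let $m_r$ be the corresponding level. As $r\to1$, we have $X_r\to X$ and $m_r\to m$
uniformly, and the $m_r$ are uniformly Lipschitz. Given $U'\Subset U$, the level $m_r$ is strict on $U'$ for $r$ near $1$.
Since $X_r$ has finitely many flat points in $\oD$, Proposition~\ref{p:barrier} applies at all but finitely many
$e_0\in U'$. Taking $r$ near $1$ and $e_0$ near $e$, the crosscut $\beta_{e_0}$ proves a).

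Since $m_r(e)\ge\min_{\beta_e}\la X_r,e\ra$, Lemma~\ref{l:test} gives $Lm_r\ge0$ on $U'$, and b) follows in the limit. The
same inequality shows that $Dm_r(e_0)=Dv(e_0)\in X(\oD)$ whenever $m_r$ is differentiable at a nonexceptional point $e_0$.
So for c) it suffices to show that the gradient of $f=m_r-m$ tends to $0$ in $L^2_{\mathrm{loc}}$. For a cutoff function
$\chi$ supported in $U'$,
\[
\int\chi\la B\nabla f,\nabla f\ra=-\int\chi f\,Lf+\int\chi(\tr B)f^2-\int f\la B\nabla f,\nabla\chi\ra .
\]
The nonnegative measures $Lm_r$ and $Lm$ have locally uniformly bounded mass, and $f\to0$ uniformly with $\nabla f$
bounded. Hence the right side tends to $0$.
\end{proof}

\subsection{Directions with two maxima}
If $\mu(e)=2$, there are points $p,q,p',q'$ in cyclic order on $\del D$ such that $h_e$ is weakly monotone on each of the
four arcs between them, with minima at $p,p'$ and maxima at $q,q'$. In this case we set
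\[
d(e)=m(e;p,p').
\]

\begin{lemma}\label{l:two}
If $\mu(e)=2$, then $d(-e)=-d(e)$. If some level $m(e;x,x')$ is strict, then $\mu(e)\ge2$, and if in addition $\mu(e)=2$,
then $m(e;x,x')=d(e)$.
\end{lemma}
\begin{proof}
The number $-d(-e)$ is the supremum of $\min_\gamma h_e$ over paths $\gamma$ from $q$ to $q'$. Each such path meets every
path from $p$ to $p'$, so $-d(-e)\le d(e)$. Paths along $\del D$ show that $-d(-e)\ge\max\{h_e(p),h_e(p')\}$. Hence if
$-d(-e)<t<d(e)$, the level $d(e)$ is strict, and Proposition~\ref{p:sub}a) gives a crosscut in $\{h_e>t\}$ whose endpoints
interlace $p,p'$. Ascending from these endpoints along $\del D$ produces a path from $q$ to $q'$ in $\{h_e>t\}$, a
contradiction.

Now let $\max\{h_e(x),h_e(x')\}<t<m(e;x,x')$. The points $x$ and $x'$ lie in different components of $\{h_e<t\}$, and both
components meet $\del D$. Thus $\mu(e)\ge2$. If $\mu(e)=2$, then one of these components contains $p$ and the other
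contains $p'$, so $m(e;x,x')=m(e;p,p')$.
\end{proof}

\section{Embeddedness and uniqueness}
\subsection{Self-intersections}
\begin{proposition}\label{p:emb}
Under the hypothesis of either Theorem~\ref{t:main} or Theorem~\ref{t:tc}, every $F$-minimal disk spanning $\Gamma$ is
injective on $\oD$.
\end{proposition}
\begin{proof}
Otherwise, after a translation, $X(x)=X(x')=0$ with $x\in D$ and $x'\in\oD\setminus\{x\}$. Put $g(e)=m(e;x,x')\ge0$. This
level is strict exactly where $g>0$, so $Lg\ge0$ there. By Lemma~\ref{l:two}, if $g(e)>0$ then $\mu(e)\ge2$, and if also
$\mu(e)=2$ then $g(e)=d(e)$. Since $d$ is odd, $g$ is a gap function.

We claim that $g\not\equiv0$. Let $e_0=N(x)$, so that $h_{e_0}=\operatorname{Re}z^k+O(|z|^{k+1})$, with $k\ge2$, in a small
coordinate disk about $x$ which does not contain $x'$. Let $S_1,\dots,S_k$ be the sectors of this disk where
$h_{e_0}>0$, in cyclic order, and join each $S_j$ to $\del D$ by a path $\gamma_j$ in $\{h_{e_0}>0\}$. The negative sector
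between $S_j$ and $S_{j+1}$ has opening $\pi/k$. Near $x$ it therefore lies in a closed wedge $W_j$ of opening less than
$\pi$ whose sides lie in $S_j$ and $S_{j+1}$.

Let $\beta_j$ be the crosscut which comes in along $\gamma_j$, passes within $S_j$ to one side of $W_j$, follows that
side to radius $\epsilon$, crosses $W_j$ along $|z|=\epsilon$, and returns in the same manner along the other side and
$\gamma_{j+1}$. Modulo $2$, the sum of the $\beta_j$ is a loop in the coordinate disk winding once around $x$. So one of
them, say $\beta_1$, separates $x$ from $x'$, and it does so for every small $\epsilon$.

Since $X$ is an immersion and $W_1$ has opening less than $\pi$, there is a vector $\eta$ with $\la X,\eta\ra\ge|z|$ on
$W_1$ near $x$. Fix a small $t>0$, and then take $\epsilon$ much smaller. The function $\la X,e_0+t\eta\ra$ is then positive
on $\beta_1$. Thus $g>0$ in the direction of $e_0+t\eta$, which proves the claim.

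By Proposition~\ref{p:gap}, the hypothesis of Theorem~\ref{t:tc} fails. Under that of Theorem~\ref{t:main} we get
$g=\la a,\cdot\,\ra^+$ with $a\ne0$, so $d(e)=\la a,e\ra$ off the great circle $a^\perp$. On the other hand, by Lemmas
\ref{l:saddle} and \ref{l:two}, $d$ coincides on some open set with a saddle value $v$, and $D^2v$ never vanishes. This is a
contradiction.
\end{proof}

\subsection{Comparing two disks}
Let $X_1$ and $X_2$ be $F$-minimal disks spanning $\Gamma$, with associated functions $h^i_e$, $m_i$ and $d_i$. We identify
their boundary circles by means of $X_2^{-1}\circ X_1$. Define
\begin{equation}\label{e:G}
G(e)=\sup\Big(\min_\beta h^1_e-\max_\alpha h^2_e\Big),
\end{equation}
where the supremum is over all crosscuts $\beta$ of the first disk and $\alpha$ of the second whose endpoints interlace.
This function is Lipschitz.

\begin{proposition}\label{p:G}
The function $G^+$ is a gap function. If $G(e)>0$ and $\mu(e)=2$, then $G(e)=d_1(e)-d_2(e)$.
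\end{proposition}
\begin{proof}
Suppose that $G(e)>0$, and take a pair $\beta,\alpha$ for which the difference in \eqref{e:G} is positive. Their four
endpoints show that $\mu(e)\ge2$. Let $\mu(e)=2$. Ascend along $\del D$ from the two endpoints of $\beta$. We never pass an
endpoint of $\alpha$, so we arrive at the two different maxima $q,q'$. In the same way, $\alpha$ extends to a path from $p$
to $p'$ with the same maximum. Thus the supremum may be taken over paths $\beta$ from $q$ to $q'$ and $\alpha$ from $p$ to
$p'$, and
\[
G(e)=-d_1(-e)-d_2(e)=d_1(e)-d_2(e).
\]
The right side is odd, so $G(-e)$ cannot also be positive. It remains to prove that $LG\ge0$ where $G>0$.

Replace $X_i(z)$ by $X_i(r_iz)$, with $r_i<1$, keeping the same identification of the circles. The two boundary maps now
differ by at most some $\delta$. As $r_i\to1$, we have $\delta\to0$, and the new function \eqref{e:G} converges uniformly to
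the old one. So it suffices to show, for the new disks, that $LG\ge0$ on $\{G>\delta\}$. The Gauss maps are local
diffeomorphisms away from the isolated flat points. By Sard's theorem, we may therefore choose the radii so that the
curves $N_1(\del D)$ and $\pm N_2(\del D)$ have only finitely many points in common. Discard these points, the normals at
flat points, and the antipodes of both. Let $e_0$ be any remaining direction with $G(e_0)>\delta$.

Take a maximizing sequence $\beta_n,\alpha_n$ at $e_0$. We may assume that the endpoints of $\alpha_n$ converge to
$x,x'$, and that
\[
\min_{\beta_n}h^1_{e_0}\to c,\qquad\max_{\alpha_n}h^2_{e_0}\to c',\qquad c-c'=G(e_0).
\]
Then $m_2(e_0;x,x')\le c'$. At $x$ and $x'$ we have $h^1_{e_0}\le c'+\delta<c$. So for large $n$, the crosscut $\beta_n$
avoids fixed neighborhoods of these points, and hence separates them. Thus $m_1(e_0;x,x')\ge c$, and this level is
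strict. Proposition~\ref{p:barrier} gives crosscuts $\beta_e$ of the first disk, with endpoints $y,y'$ interlacing $x,x'$,
and a local solution $v_1$ with $v_1(e_0)\ge c$.

In the second disk, every path from $y$ to $y'$ meets every path from $x$ to $x'$. Hence $m_2(-e_0;y,y')\ge-c'$. This level
is also strict, because $h^2_{e_0}\ge c-\delta>c'$ at $y$ and $y'$. Applying Proposition~\ref{p:barrier} at $-e_0$, we get
crosscuts $\alpha_{-e}$ of the second disk, with endpoints interlacing $y,y'$, and a local solution $v_2$ with
$v_2(-e_0)\ge-c'$.

The pair $\beta_e,\alpha_{-e}$ competes in \eqref{e:G}. By the choice of $e_0$, at most one of the two vectors $\tau$ is
nonzero. Therefore, near $e_0$,
\[
G(e)\ge v_1(e)+v_2(-e)-C\big(\la\tau,e\ra^-\big)^2
\]
for some $\tau\perp e_0$. At $e_0$ the right side is at least $c-c'=G(e_0)$, so equality holds there.
Lemma~\ref{l:test} completes the proof.
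\end{proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:tc}}
By Proposition~\ref{p:emb}, $X_1$ and $X_2$ are embedded, so we need only show that they have the same image.
Propositions \ref{p:gap} and \ref{p:G} leave two possibilities: either $G\le0$ everywhere, or $\mu\le2$ and
$G^+=\la a,\cdot\,\ra^+$ with $a\ne0$.

Suppose first that $G\le0$. Then $m_1(e;x,x')=m_2(e;x,x')$ for all $x,x'\in\del D$ and all $e$. Indeed, if $m_1>t>m_2$, then
$m_1$ is strict. Proposition~\ref{p:sub}a) gives a crosscut of the first disk above $t$, interlacing a path from $x$ to
$x'$ in the second disk below $t$, and so $G(e)>0$. In the same way, $m_2>m_1$ would give $G(-e)>0$.

Let $s$ be a point of the first disk which is not flat, and take $e_0$, $v$, $x$ and $x'$ as in Lemma~\ref{l:saddle}. Near
$e_0$, the level $m_2(\,\cdot\,;x,x')$ is strict and equal to $v$. By Proposition~\ref{p:sub}c) and the continuity of $Dv$,
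\[
X_1(s)=Dv(e_0)\in X_2(\oD).
\]
Such points $s$ are dense, so $X_1(\oD)\subset X_2(\oD)$. By symmetry the images are equal.

Now suppose that $\mu\le2$ and $G^+=\la a,\cdot\,\ra^+$. By Proposition~\ref{p:G} and the oddness of $d_i$, we have
$d_1-d_2=\la a,\cdot\,\ra$ off $a^\perp$. Let $s$ be a point of the first disk which is not flat and has
$\la a,N_1(s)\ra\ne0$; these points are again dense. Choose the sign of $e_0=\pm N_1(s)$ so that $\la a,e_0\ra<0$, and take
$v$, $x$ and $x'$ as before. For $e$ near $e_0$, Lemma~\ref{l:two} gives $d_1(e)=v(e)$, so
\[
d_2(e)=v(e)-\la a,e\ra>v(e)>\max\{h_e(x),h_e(x')\}.
\]
Descending along $\del D$ from $x$ and from $x'$ leads to the two different minima $p,p'$, because $m_1(e;x,x')$ is strict.
Hence $m_2(e;x,x')=d_2(e)$, and this level is strict. Proposition~\ref{p:sub}c) now gives $X_1(s)-a\in X_2(\oD)$. By
density, $\Gamma-a$ is contained in $X_2(\oD)$, and so in the convex hull of $\Gamma$. This is impossible for $a\ne0$.
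\qed

\section{Two disks with total curvature below $4\pi$}
We finally prove Theorem~\ref{t:fail}. The example is an octagon on a long frustum with rectangular cross-section. A disk
spanning it can follow either pair of opposite faces, much as in the theory of Jenkins and Serrin \cite{JS}. The total
curvature compares the rates at which the faces widen in the Euclidean norm, while the energy compares them using $F$, and
we arrange for the two comparisons to disagree.

We use two theorems of White. Let $S$ be a smooth closed convex surface with positive curvature.
\begin{itemize}
\item Every smooth Jordan curve on $S$ bounds a smooth embedded disk which minimizes $\calF$ among smooth embedded disks with
that boundary \cite{W91}.
\item If Jordan curves on $S$ converge smoothly to a smooth Jordan curve, and bound smooth embedded $F$-minimal disks of
bounded area, then a subsequence of these disks converges smoothly to an embedded $F$-minimal disk \cite{W87,W91}.
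\end{itemize}

\subsection{The curves}
Any two unit vectors have a common perpendicular. Since $F$ is not constant, we can therefore choose an orthonormal basis
$n_1,n_2,n_3$, with coordinates $x_1,x_2,x_3$, such that
\[
f_1:=F(n_1)>f_2:=F(n_2).
\]
Choose $0<k_2<k_1<k_2f_1/f_2$, so small that the functions $\ell_i(t)=f_i+k_it$ are positive for $|t|\le3$. For large $T$,
consider the frustum
\[
|x_1|\le\ell_1(x_3/T),\qquad|x_2|\le\ell_2(x_3/T),\qquad|x_3|\le3T .
\]
For $|\sigma|\le\frac12$, let $P_\sigma$ be the following octagon on its boundary. It consists of the parts of the four long
edges between the heights $(\sigma-1)T$ and $(\sigma+1)T$, the two segments parallel to $n_1$ joining their lower ends, and
the two segments parallel to $n_2$ joining their upper ends. With $R^2=T^2+k_1^2+k_2^2$, the exterior angles are
$\arccos(k_1/R)$ at the lower vertices and $\arccos(-k_2/R)$ at the upper ones. Hence
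\[
\kappa(P_\sigma)=4\pi-4\big(\arcsin(k_1/R)-\arcsin(k_2/R)\big)<4\pi .
\]

We smooth these data at a scale $\rho$ which is very small in terms of $T$. Round off the frustum so that it remains convex
and is cylindrical along the long edges for $|x_3|\le2T$. Each short side of $P_\sigma$, with the adjacent thirds of the two
long sides, lies in one face. Move this arc by $O(\rho)$ into the flat part of that face, and round its two corners by
convex plane arcs. This does not change its total curvature. Along the middle third of each long side, let the curve drift
across the rounded edge, which adds $O(\rho)$ to the total curvature. Finally, perturb the surface slightly in $C^\infty$ to
give it positive curvature, and carry the curves along by radial projection. The result is a smooth family of smooth Jordan
curves $\Gamma_\sigma$, $|\sigma|\le\frac12$, on one positively curved convex surface $S$, with $\kappa(\Gamma_\sigma)<4\pi$.

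\subsection{Energy estimates}
Constants implied by $O(\cdot)$ are now independent of $T$ and $\sigma$. For $\lambda\in[\sigma-1,\sigma+1]$, put
\begin{equation}\label{e:E}
I_\sigma(\lambda)=\int_{\sigma-1}^{\lambda}4f_2\ell_1\,dt+\int_{\lambda}^{\sigma+1}4f_1\ell_2\,dt
=I_\sigma(0)-b\lambda^2,\qquad b=2(f_1k_2-f_2k_1)>0 .
\end{equation}
Let $\Sigma_\sigma$ be a minimizing embedded disk spanning $\Gamma_\sigma$. The curve divides $S$ into an upper and a lower
disk. Truncate either one by a horizontal plane at unit distance from $\Gamma_\sigma$, close it with the flat cross-section,
and smooth the crease. Comparison with these two disks gives
\begin{equation}\label{e:upper}
\calF(\Sigma_\sigma)\le T\min\{I_\sigma(\sigma-1),I_\sigma(\sigma+1)\}+O(1).
\end{equation}

For a lower bound, let $w_i=DF(n_i)$. Then $F(\nu)\ge|\la w_i,\nu\ra|$, with equality only when $\nu$ is parallel to $n_i$.
In particular, $\la w_i,n_i\ra=f_i$ and $|\la w_i,n_j\ra|<f_j$ for $\{i,j\}=\{1,2\}$, so the horizontal parts of $w_1$ and
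$w_2$ are independent. There is therefore a linear function $\zeta=x_3+c_1x_1+c_2x_2$ which vanishes on both vectors.

Apart from intervals of length $O(1/T)$ at the ends of $[\sigma-1,\sigma+1]$, each plane $\zeta=tT$ meets $\Gamma_\sigma$
transversally in four points, with horizontal coordinates $(\pm\ell_1(t),\pm\ell_2(t))+O(1/T)$. For almost every such $t$,
the plane is transverse to $\Sigma_\sigma$, and the section contains two disjoint arcs joining these points in pairs.
Endpoints of disjoint arcs in a disk cannot interlace. So either each arc joins two points with the same sign of $x_2$, and
we say that $t$ has type I, or each joins two points with the same sign of $x_1$, which is type II. An arc of type II would
interlace an arc of type I at any higher level, which is impossible. Hence there is a number
$\lambda_\sigma\in[\sigma-1,\sigma+1]$ such that the transverse levels below it have type I, and those above it have type II.

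Because $\zeta(w_2)=0$, the flux form of $w_2$ is
\[
\big(\la w_2,n_1\ra\,dx_2-f_2\,dx_1\big)\wedge d\zeta .
\]
The integral of the first factor along an arc of type I has absolute value $2f_2\ell_1(t)+O(1/T)$. In the same way, $w_1$
gives $2f_1\ell_2(t)+O(1/T)$ along an arc of type II. Use the inequality $F(N)\ge|\la w_2,N\ra|$ below the level
$\lambda_\sigma$, and $F(N)\ge|\la w_1,N\ra|$ above it. The coarea formula gives
\[
\calF(\Sigma_\sigma)\ge T\,I_\sigma(\lambda_\sigma)-O(1).
\]
Together with \eqref{e:E} and \eqref{e:upper}, this yields
\begin{equation}\label{e:lambda}
\lambda_\sigma^2\ge(1+|\sigma|)^2-O(1/T).
\end{equation}

\subsection{Proof of Theorem~\ref{t:fail}}
By \eqref{e:lambda}, we can fix $T$ so large that $|\lambda_\sigma|>\frac34$ for all $\sigma$. Since
$|\lambda_\sigma-\sigma|\le1$, the number $\lambda_\sigma$ is positive for $\sigma=\frac12$ and negative for
$\sigma=-\frac12$. Some $\sigma_0$ therefore lies in the closure of both $\{\sigma:\lambda_\sigma>0\}$ and
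$\{\sigma:\lambda_\sigma<0\}$. The areas are bounded by \eqref{e:upper}, so approaching $\sigma_0$ through these two sets
produces embedded $F$-minimal disks $\Sigma^+$ and $\Sigma^-$ spanning $\Gamma_{\sigma_0}$. Choose $|t|<\frac14$ such that the
plane $\zeta=tT$ is transverse to both. Since the convergence is smooth, this level has type I for $\Sigma^+$ and type II for
$\Sigma^-$. The two disks are therefore distinct. \qed

\begin{remark}
Since $\kappa(\Gamma_{\sigma_0})<4\pi$, it follows from \eqref{e:milnor} and Sard's theorem that some height function has
exactly two critical points on this curve, both nondegenerate. Stretch $\RR^3$ in that direction by a factor tending to
infinity. As in \cite{Mi}, the total curvature of the image curve tends to $2\pi$, while the images of $\Sigma^\pm$ are
critical for a linearly transformed integrand. Thus the constant term $2\pi$ in Theorem~\ref{t:tc} cannot be increased.
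\end{remark}

\end{document}
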